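\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand\labelenumi{(\roman{enumi})}
\newcommand\cM{\mathscr{M}}
\newcommand\cN{\mathscr{N}}
\newcommand\cF{\mathscr{F}}
\newcommand\BR{\mathbb{R}}
\newcommand\BZ{\mathbb{Z}}
\newcommand\e{\mathrm{e}}
\newcommand\One{\mathbf{1}}
\newcommand\vep{\varepsilon}
\newcommand\vp{\varphi}
\newcommand\wrt{\,\mathrm{d}}

\begin{document}

\title[The uncentred maximal operator]{The uncentred Hardy--Littlewood maximal operator\\ on coverings of closed manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the critical exponent for the $L^p$ boundedness of the uncentred Hardy--Littlewood maximal operator on the universal covering of every closed nonpositively curved manifold of rank one. The result holds, more generally, on geodesic spaces with a cocompact discrete group of isometries that contains a contracting element. The exponent is always finite.

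On symmetric spaces the exponent equals $2$, by a theorem of Ionescu. We show that in general it is governed by the flat half-planes, and that it may be arbitrarily large. For a closed three-manifold of rank one the operator is bounded on $L^p$ exactly when $p>2h^2/(h^2-h_S^2)$, where $h$ is the volume entropy of the manifold and $h_S$ is the largest entropy of its Seifert pieces.
\end{abstract}

\maketitle

\section{Introduction}

This paper deals with the uncentred Hardy--Littlewood (HL) maximal operator on Riemannian coverings of closed manifolds, and especially on universal coverings of closed manifolds of nonpositive curvature.

On a metric measure space $(X,d,\mu)$ the centred and the uncentred HL maximal functions of $f$ are
\[
\cM f(x):=\sup_{r>0}\frac1{\mu(B_r(x))}\int_{B_r(x)}|f|\wrt\mu
\quad\text{and}\quad
\cN f(x):=\sup_{B\ni x}\frac1{\mu(B)}\int_B|f|\wrt\mu ,
\]
where $B$ ranges over metric balls. Following S.~Meda, S.~Pigola, A.G.~Setti and G.~Veronelli \cite{MPSV}, we write $I_X$ and $J_X$ for the intervals of exponents $p$ such that $\cM$ and $\cN$, respectively, are bounded on $L^p(X)$. If $\mu$ is locally doubling, then balls of radius at most $1$ give operators of weak type $(1,1)$, so only large balls matter.

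The subject starts from two theorems on symmetric spaces $\mathbb X$ of the noncompact type:
\begin{enumerate}
\item $\cM$ is of weak type $(1,1)$, by J.-O.~Str\"omberg \cite{Str};
\item $J_{\mathbb X}=(2,\infty]$, by A.D.~Ionescu \cite{I1,I2}.
\end{enumerate}
The question raised in \cite{MPSV} is what remains of these results when the symmetry is removed. For the centred operator there has been substantial progress. N.~Chalmoukis, Meda and F.~Santagati \cite{CMS} obtained the sharp range on Gromov hyperbolic spaces with pinched exponential growth, and K.~Fujiwara and A.~Nevo \cite{FN} treated several classes of groups.

The uncentred operator is more fragile. It is unbounded on $L^p$ for all finite $p$ on the connected sum of two hyperbolic spaces of different curvatures \cite[Theorem~6.1]{MPSV}, and on certain trees with bounded geometry \cite{LMSV}. H.-Q.~Li \cite{Li} determined its range on some manifolds with cusps, and a variant with half balls on Damek--Ricci spaces is studied in \cite{CMPS}. The failures in \cite{MPSV,LMSV} come from the presence of two different rates of growth. This cannot happen on a normal covering of a closed manifold, although Fujiwara's example of $\mathrm{Sol}$ \cite{F} shows that some geometric assumption is still needed.

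Suppose then that $M$ is the universal covering of a closed nonpositively curved manifold, and that $M$ is irreducible. By rank rigidity \cite{B2,BS}, either $M$ is symmetric or it has \emph{rank one}, that is, some geodesic carries no nonzero parallel normal Jacobi field. A manifold of rank one may contain many flats, and need not be Gromov hyperbolic. To our knowledge it was not known whether $J_M$ always contains a finite exponent. Since Ionescu's range does not depend on the rank of the symmetric space, one might expect that $J_M=(2,\infty]$.

We show that $J_M$ always contains finite exponents, that its left endpoint need not be $2$, and we identify this endpoint. Denote by $h$ the volume entropy, by $p'$ the index conjugate to $p$, and set
\[
S_rf(x):=\int_{B_r(x)}f\wrt\mu
\qquad\text{and}\qquad
\vp_w:=\e^{-h\,d(w,\cdot)/p}.
\]
We say that \emph{condition $(H_p)$} holds if for each $\vep>0$ there is a constant $C$ such that
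\begin{equation}\label{f:Hp}
\|S_rf\|_p\le C\e^{(h/p'+\vep)r}\|f\|_p
\qquad\text{and}\qquad
S_r\vp_w\le C\e^{(h/p'+\vep)r}\vp_w
\end{equation}
for all $r\ge1$, all $f$ in $L^p$ and all points $w$. Only one radius at a time appears in \eqref{f:Hp}. On real hyperbolic space these are the classical estimates behind Herz's majorisation principle \cite{H}, and they hold for $p\ge2$.

Our main result, Theorem~\ref{t:main}, states that
\[
p_M:=\inf\{p>1:(H_p)\text{ holds}\}
\]
is finite, that $\cN$ is bounded on $L^p(M)$ for $p>p_M$, and that it is not of weak type $(p,p)$ for $p<p_M$. The proof does not use curvature. It only requires a contracting deck transformation. Thus it also applies to \emph{every} Riemannian metric on a closed manifold with nonelementary relatively hyperbolic fundamental group, for instance on a connected sum of two closed manifolds with infinite fundamental groups.

In nonpositive curvature, $(H_p)$ need only be checked along geodesics that bound a flat half-plane (Theorem~\ref{t:flat}). If $h_\flat$ denotes the entropy of these geodesics, and $M$ contains a convex product $Y\times\BR$ in which $Y$ has growth rate $h_Y$, then
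\[
\frac{2h^2}{h^2-h_Y^2}\le p_M\le\frac{2h}{h-h_\flat}.
\]
So Ionescu's theorem extends to $M$ when $h_\flat=0$, and it fails whenever the fundamental group contains $F_2\times\BZ$. In dimension three the answer is explicit (Theorem~\ref{t:three}):
\[
J_M=\Big(\frac{2h^2}{h^2-h_S^2},\infty\Big],
\]
where $h_S$ is the largest entropy of a Seifert piece, and $h_S=0$ if there is none. As the metric on a single graph manifold varies, this threshold takes all sufficiently large values.

The reason for the failure is the following. A typical long geodesic in a manifold of rank one follows every prescribed segment at some time, and in particular it follows long vertical segments in $Y\times\BR$. A ball centred at the end of such a segment overlaps a large ball behind it far more than it would in hyperbolic space. In a symmetric space of higher rank typical geodesics avoid the singular directions, and this effect is absent.

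Our main external tool is W.~Yang's counting theory for groups with a contracting element \cite{Y}. The decomposition of triangles in Lemma~\ref{l:tripod} is modelled on the one used for relatively hyperbolic groups, for instance in \cite{DS}, and the upper bound rests on a stopping time argument of Calder\'on--Zygmund type. We do not treat reducible manifolds, and outside dimension three we settle the endpoint $p=p_M$ only when $p_M=2$.

Section~\ref{s:prelim} collects notation and two geometric lemmata. The critical exponent is determined in Section~\ref{s:critical}. Section~\ref{s:flat} relates it to flat half-planes, and Section~\ref{s:three} computes it for three-manifolds.

The letter $C$ stands for a positive constant that may change at each occurrence. It depends only on the space and on parameters, such as $p$ and $\vep$, that have already been fixed. We write $A\asymp B$ if $C^{-1}A\le B\le CA$.

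\section{Notation and preliminary results}\label{s:prelim}

Throughout, $X$ is a proper geodesic metric space, and $\Gamma$ is a group, not virtually cyclic, that acts on $X$ properly and cocompactly by isometries. The measure $\mu$ is $\Gamma$-invariant, locally doubling, and positive and finite on balls. We fix a point $o$ and write $|x|:=d(o,x)$. We also fix a geodesic $[x,y]$ for each pair of points.

An element $\phi$ of $\Gamma$ is \emph{contracting} if $k\mapsto o_k:=\phi^ko$ is a quasi-isometric embedding of $\BZ$, and the balls disjoint from its image have nearest point projections onto that image of uniformly bounded diameter. We call $X$ \emph{admissible} if $\Gamma$ contains such an element, and we assume this from now on. Universal coverings of closed nonpositively curved manifolds of rank one and dimension at least $2$ are admissible \cite{B1,BF}. So is $X$ whenever $\Gamma$ is hyperbolic relative to proper subgroups \cite{Si,Y}. Metric graphs are allowed, so the results of Section~\ref{s:critical} also apply to Cayley graphs.

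For each $x$ choose an integer $\tau(x)$ such that $o_{\tau(x)}$ is nearest to $x$ among the points $o_k$. Contracting sets are strongly constricting and Morse (see \cite[Section~2]{ACT}). Hence there is a positive integer $\kappa$ with the following property:
\begin{equation}\label{f:contr}
\parbox{0.82\textwidth}{if $|\tau(x)-\tau(y)|\ge\kappa$, then every geodesic from $x$ to $y$ passes within $\kappa$ of $o_k$ for each $k$ in the closed interval between $\tau(x)$ and $\tau(y)$.}
\end{equation}

Set $Z:=\Gamma o$. For $c$ in $Z$ and $A\subset Z$, from now on $B_r(c)$ is the set of points \emph{of $Z$} at distance at most $r$ from $c$, and $N_r(A):=\bigcup_{c\in A}B_r(c)$. Given $\nu>0$ and $g$ in $\Gamma$, a geodesic has a \emph{$(\nu,g)$-barrier} if it passes within $\nu$ of both $\gamma o$ and $\gamma go$ for some $\gamma$ in $\Gamma$. We need the cocompact case of \cite[Theorems~B and~C]{Y}.

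\begin{theorem}[Yang]\label{t:Yang}
There are positive numbers $h$ and $\nu$ for which the following hold:
\begin{enumerate}
\item $\sharp B_r(c)\asymp\e^{hr}$ for all $c$ in $Z$ and $r\ge0$;
\item for every $g$ in $\Gamma$, the set of points of $Z$ that are joined to $o$ by a geodesic without $(\nu,g)$-barriers has exponential growth rate less than $h$.
\end{enumerate}
\end{theorem}

Choose $R$ so that the balls $Q_z\subset X$ with radius $R$ and centres $z$ in $Z$ cover $X$. They have equal measure and bounded overlap. The maps
\[
f\mapsto\Big(z\mapsto\int_{Q_z}f\wrt\mu\Big)
\qquad\text{and}\qquad
g\mapsto\sum_{z\in Z}g(z)\One_{Q_z}
\]
are bounded between $L^p(X)$ and $\ell^p(Z)$. They compare integrals over large balls of $X$ with sums over balls of $Z$, at the price of a bounded change of centres and radii. By Theorem~\ref{t:Yang}~(i) such a change alters volumes by a bounded factor. Consequently, for $p>1$, the strong and the weak type $(p,p)$ of $\cN$ and condition $(H_p)$ are equivalent to their analogues on $Z$ with counting measure. We shall work on $Z$, and keep the symbols $\cN$ and $S_r$.

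We identify a nonnegative kernel $k$ on $Z\times Z$ with the operator $kf(c):=\sum_xk(c,x)f(x)$, whose norm on $\ell^p$ is denoted by $\|k\|_p$. If its row sums are at most $A$ and its column sums at most $B$, then $\|k\|_p\le A^{1/p'}B^{1/p}$. For $w$ in $Z$ define
\[
\|k\|_{p,w}:=\max\big(\|k\|_p,\ \|k\vp_w/\vp_w\|_\infty\big).
\]
This norm is monotone and submultiplicative, and $(H_p)$ says that $\sup_w\|S_r\|_{p,w}\le\e^{hr/p'+o(r)}$.

Given a constant $D$, let $U_t$ be the indicator function of the set of pairs $(u,v)$ such that $|d(u,v)-t|\le D$ and $u$ lies within $D$ of $[w,v]$. Its row sums are at most $C\e^{ht}$, its column sums are bounded, and $d(w,v)-d(w,u)=t+O(1)$ on its support. Therefore $U_t$ and its transpose satisfy
\begin{equation}\label{f:U}
\|U_t\|_{p,w}\le C\e^{ht/p'}
\qquad\text{and}\qquad
\|U_t^*\|_{p,w}\le C\e^{ht/p},
\end{equation}
with $C$ independent of $t$ and $w$.

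\begin{definition}
A point $z$ of $Z$ is a \emph{$K$-gate} for the pair $(a,b)$ if, for every $y$ in $X$, the union of any geodesic from $a$ to $y$ with any geodesic from $y$ to $b$ passes within $K$ of $z$.
\end{definition}

Taking $y=b$, we see that every $K$-gate for $(a,b)$ lies within $K$ of $[a,b]$. Hence at most $C(\ell+1)$ of them have their distance from $a$ in a given interval of length $\ell$.

\begin{lemma}\label{l:tripod}
There exist $K\ge1$, $\delta$ in $(0,h)$ and a symmetric subset $\cF$ of $Z\times Z$ for which the following hold:
\begin{enumerate}
\item $\sharp\{z\in B_t(u):(u,z)\in\cF\}\le C\e^{\delta t}$ for all $u$ and $t$;
\item for all $w$, $c$, $x$ in $Z$ there are a $K$-gate $u$ for $(w,c)$ and a $K$-gate $z$ for $(w,x)$ such that $(u,z)\in\cF$ and
\[
d(c,u)+d(u,z)+d(z,x)\le d(c,x)+K.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Set $K:=4\kappa+|o_\kappa|$. Let $\cF$ consist of the pairs joined by some geodesic without $(\nu,\phi^{2n})$-barriers, where $n$ is a large integer to be chosen. Then (i) follows from Theorem~\ref{t:Yang}~(ii).

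To prove (ii), call $go$ a \emph{crossing point} if one of the numbers $\tau(g^{-1}c)$ and $\tau(g^{-1}x)$ is at most $-2\kappa$ and the other is at least $2\kappa$. By \eqref{f:contr} crossing points lie within $\kappa$ of $[c,x]$.

We claim that each crossing point is a $K$-gate for $(w,c)$ or for $(w,x)$. By symmetry we may assume that $g$ is the identity, that $\tau(x)\ge2\kappa$ and that $\tau(w)\le0$. If $\tau(y)\ge\kappa$, then every geodesic from $w$ to $y$ passes within $\kappa$ of $o$. Otherwise every geodesic from $y$ to $x$ passes within $\kappa$ of $o_\kappa$. So $o$ is a $K$-gate for $(w,x)$, as claimed.

Assign to each crossing point a point of $[c,x]$ within $\kappa$ of it, and list $c$, the crossing points and $x$ in the resulting order. Let $z$ be the first term after $c$ that is a $K$-gate for $(w,x)$, and let $u$ be the preceding term. Then $u$ is a $K$-gate for $(w,c)$, and $d(c,u)+d(u,z)+d(z,x)\le d(c,x)+4\kappa$.

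It remains to show that $[u,z]$ has no $(\nu,\phi^{2n})$-barrier. Suppose that it has one. After a translation, $[u,z]$ passes within $\nu$ of $o_{-n}$ and of $o_n$, say in this order. Then
\begin{equation}\label{f:chain}
d(c,u)+d(u,o_{-n})+d(o_{-n},o_n)+d(o_n,z)+d(z,x)\le d(c,x)+4\kappa+4\nu .
\end{equation}
If $\tau(c)>-2\kappa$, then both $[c,o_{-n}]$ and $[o_{-n},o_n]$ pass within $\kappa$ of $o_{-2\kappa}$, so that
\[
d(c,o_{-n})+d(o_{-n},o_n)\ge d(c,o_n)+2\,d(o_{-n},o_{-2\kappa})-4\kappa .
\]
This contradicts \eqref{f:chain} if $n$ is large. Hence $\tau(c)\le-2\kappa$, and similarly $\tau(x)\ge2\kappa$, so $o$ is a crossing point. Since $[o_{-n},o_n]$ passes within $\kappa$ of $o$, \eqref{f:chain} shows that $d(c,o)-d(c,u)$ and $d(o,x)-d(z,x)$ are both at least $|o_n|-6\kappa-4\nu$. For large $n$ this places $o$ strictly between the consecutive terms $u$ and $z$, which is absurd.
\end{proof}

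Henceforth ``gate'' means $K$-gate. For an integer $t\ge0$, let $V_t(c)$ be the set of all $z$ with $\lfloor d(c,z)\rfloor=t$ for which there is a gate $u$ for $(o,c)$ with $(u,z)\in\cF$ and $d(c,u)+d(u,z)\le d(c,z)+K$. Summing over the position of $u$ along $[o,c]$, we get
\begin{equation}\label{f:V}
\sharp V_t(c)\le C\e^{\delta t}.
\end{equation}
Lemma~\ref{l:tripod}, with $w=o$, has the following consequence: for all $c$ and $x$ in $Z$
\begin{equation}\label{f:z}
\parbox{0.82\textwidth}{there are $t\ge0$ and $z$ in $V_t(c)$ such that $z$ is a gate for $(o,x)$ and $d(z,x)\le d(c,x)-t+K$.}
\end{equation}

\begin{lemma}\label{l:exp}
For every finite subset $A$ of $Z$ and every $L\ge0$ we have $\sharp N_L(A)\ge C^{-1}\e^{hL}\,\sharp A$.
\end{lemma}

\begin{proof}
Fix $c$ in $A$. By \eqref{f:V}, the number of $x$ in $B_L(c)$ for which \eqref{f:z} holds with some $t\ge t_0$ is at most $C\sum_{t\ge t_0}\e^{\delta t+h(L-t)}$. Choose $t_0$, independently of $c$ and $L$, so that these points and those of $B_{L-t_0}(c)$ together fill at most half of $B_L(c)$. For each remaining $x$, the point $c$ lies within $t_0+K$ of $[o,x]$ and $L-t_0<d(c,x)\le L$. A given $x$ therefore arises in this way from a bounded number of points $c$.
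\end{proof}

\section{The critical exponent}\label{s:critical}

Define $p_X:=\inf\{p>1:(H_p)\text{ holds}\}$. Since $\|S_r\One_{\{o\}}\|_p\asymp\e^{hr/p}$, condition $(H_p)$ forces $p\ge2$.

\begin{theorem}\label{t:main}
Suppose that $X$ is admissible and that $1<p<\infty$. The following hold:
\begin{enumerate}
\item if $\cN$ is of weak type $(p,p)$, then $(H_p)$ holds;
\item if $(H_p)$ holds, then $\cN$ is bounded on $L^q(X)$ for every $q>p$;
\item $(H_p)$ holds for $p=2h/(h-\delta)$, where $\delta$ is as in Lemma~\ref{l:tripod}.
\end{enumerate}
In particular, $2\le p_X<\infty$ and $(p_X,\infty]\subseteq J_X\subseteq[p_X,\infty]$.
\end{theorem}

We begin with the test functions. The next lemma shows that the overlap of any two balls, however atypical their position, is felt by the maximal function of every large ball.

\begin{lemma}\label{l:test}
There is a constant $C$ with the following property. Suppose that $w,c\in Z$, that $r,\Delta\ge0$, and that $A$ is a subset of $B_r(c)$ on which $d(w,\cdot)\le d(w,c)+r-\Delta$. Then for all sufficiently large $\rho$ the ball $E:=B_\rho(o)$ satisfies
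\[
\sharp\big\{\cN\One_E\ge C^{-1}\e^{-hr}\,\sharp A\big\}\ge C^{-1}\e^{h\Delta}\,\sharp E .
\]
\end{lemma}

\begin{proof}
We may assume that $w=o$ and $c=go$. Set $n:=\rho-r+\Delta-4\nu$, and let $Y$ be the set of all $y$ in $B_n(o)$ such that
\begin{equation}\label{f:barrier}
|\gamma o|+|c|+d(\gamma c,y)\le|y|+4\nu
\qquad\text{for some }\gamma\in\Gamma .
\end{equation}
If $|g'o|\le n$ and $[o,g'o]$ has a $(\nu,g)$-barrier, then $g'o$ or $g'^{-1}o$ belongs to $Y$, according to the order in which the two points of the barrier are met. By Theorem~\ref{t:Yang}, $\sharp Y\ge C^{-1}\e^{hn}$ for all large $n$, with $C$ independent of $g$.

Take $y$ in $Y$ and $\gamma$ as in \eqref{f:barrier}, and set $L:=d(\gamma c,y)$. The ball $B_{L+r}(\gamma c)$ contains both $B_r(y)$ and $N_L(\gamma A)$. The latter set is contained in $E$, because each of its points $x$ satisfies
\[
|x|\le|\gamma o|+\big(|c|+r-\Delta\big)+L\le\rho .
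\]
By Lemma~\ref{l:exp} the average of $\One_E$ over this ball is at least $C^{-1}\e^{-hr}\sharp A$. So $\cN\One_E$ has this lower bound on $N_r(Y)$. By Lemma~\ref{l:exp} again, $\sharp N_r(Y)\ge C^{-1}\e^{h(n+r)}\ge C^{-1}\e^{h\Delta}\sharp E$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
We start with (i). For each integer $\Delta$ in $[0,2r]$ consider
\[
A_\Delta:=\{x\in B_r(c):r-\Delta-1<d(w,x)-d(w,c)\le r-\Delta\}.
\]
Lemma~\ref{l:test} and the weak type estimate give $\sharp A_\Delta\le C\e^{hr-h\Delta/p}$. On $A_\Delta$ we have $\vp_w\le C\e^{-h(r-\Delta)/p}\vp_w(c)$. Summing over $\Delta$ yields $S_r\vp_w(c)\le C(r+1)\e^{hr/p'}\vp_w(c)$.

Next, let $f\ge0$ be finitely supported, and set $A:=\{S_rf>\lambda\}$. Then $\cN f>C^{-1}\e^{-hr}\lambda$ on $N_r(A)$. By Lemma~\ref{l:exp},
\[
\e^{hr}\,\sharp A\le C\big(\e^{hr}/\lambda\big)^p\,\|f\|_p^p .
\]
Thus $S_r$ is of weak type $(p,p)$ with constant $C\e^{hr/p'}$. Its norms on $\ell^1$ and on $\ell^\infty$ are at most $C\e^{hr}$. By Marcinkiewicz's theorem, $\|S_r\|_q\le C\e^{(h/p'+\vep)r}$ for some $q<p$ and for some $q>p$, and by the Riesz--Thorin theorem the same holds for $q=p$. This proves (i).

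\smallskip
We now prove (iii). Let $\Phi_t$ be the indicator function of the set of pairs in $\cF$ whose distance has integer part $t$, and take $D=K$ in the definition of $U_t$. Lemma~\ref{l:tripod}~(ii) gives the pointwise inequality of kernels
\[
S_r\le\sum_{i+t+l\le r+K}U_i^*\,\Phi_t\,U_l ,
\]
where $i$, $t$, $l$ are nonnegative integers. By Lemma~\ref{l:tripod}~(i), $\|\Phi_t\|_{p,w}\le C\e^{(\delta+h/p)t}$. For the given value of $p$ we have $\delta+h/p=h/p'$. Together with \eqref{f:U}, this shows that $\|S_r\|_{p,w}\le C(r+1)^3\e^{hr/p'}$.

\smallskip
It remains to prove (ii). By interpolation with $\ell^\infty$, it is enough to show that $\cN$ is of weak type $(q,q)$ for each $q>p$. We may assume that $f\ge0$ and consider only integer radii.

\smallskip
\emph{Step I: decomposition of the averages.} For $z$ in $Z$ and $n$ in $\BZ$ define
\[
D_n(z):=\{x\in Z:\lfloor|x|\rfloor=n,\ z\text{ is a gate for }(o,x)\}
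\]
and
\[
F_n(z):=\e^{-h(n-|z|)}\sum_{x\in D_n(z)}f(x).
\]
If $x\in D_n(z)$, then $d(z,x)\le|x|-|z|+2K$. Hence $\sharp D_n(z)\le C\e^{h(n-|z|)}$, and by H\"older's inequality
\begin{equation}\label{f:Holder}
\e^{h(n-|z|)}F_n(z)^q\le C\sum_{x\in D_n(z)}f(x)^q .
\end{equation}
For integers $t\ge0$ and $|s|\le t+1$, let $k_{t,s}(c,z)$ be $1$ if $z\in V_t(c)$ and $\lfloor|z|-|c|\rfloor=s$, and $0$ otherwise. For an integer $j$ set
\[
T_{j,t,s}f(c,r):=\e^{-ht}\,k_{t,s}F_n(c),
\qquad\text{where}\quad n:=\lfloor|c|\rfloor+r+s-t-j .
\]
With this value of $n$,
\begin{equation}\label{f:level}
n-|z|=r-t-j+O(1)\qquad\text{whenever }k_{t,s}(c,z)=1 .
\end{equation}

Suppose that $x\in B_r(c)$, and take $t$ and $z$ as in \eqref{f:z}. Then $k_{t,s}(c,z)=1$ for some $s$, and $|x|\le|z|+r-t+K$. So $x$ belongs to $D_n(z)$, where $n$ corresponds to some $j\ge-K-2$. Therefore
\begin{equation}\label{f:decomp}
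\frac1{\sharp B_r(c)}\sum_{x\in B_r(c)}f(x)\le C\sum_{j\ge-K-2}\e^{-hj}\sum_{t\ge0}\ \sum_{|s|\le t+1}T_{j,t,s}f(c,r).
\end{equation}

\emph{Step II: estimates for one kernel.} Set $m_{t,s}:=\e^{-ht}\|k_{t,s}\|_\infty$. By \eqref{f:V}, $m_{t,s}\le C\e^{-(h-\delta)t}$. Since $k_{t,s}\le S_{t+1}$, the two inequalities in $(H_p)$, the second one with $w=o$, give
\[
\|k_{t,s}\|_p\le C\e^{(h/p'+\vep)t}
\qquad\text{and}\qquad
m_{t,s}\le C\e^{-h(t-s)/p+\vep t}.
\]
Interpolate each of these with the preceding bound, with weights $p/q$ and $1-p/q$. If $\vep$ is small, we find $\eta>0$ such that
\begin{equation}\label{f:gain}
\e^{-ht/q'}\|k_{t,s}\|_q\le C\e^{-\eta t}
\qquad\text{and}\qquad
\e^{h(t-s)/q}\,m_{t,s}\le C\e^{-\eta t}.
\end{equation}

\emph{Step III: the stopping time.} Fix $j$, $t$, $s$ with $m_{t,s}>0$, and $\lambda>0$. Let $\Omega$ be the union of all balls $B_r(c)$ such that $T_{j,t,s}f(c,r)>\lambda$. We claim that
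\begin{equation}\label{f:claim}
\sharp\Omega\le C\,(t+1)\,\e^{hj-q\eta t}\,\lambda^{-q}\,\|f\|_q^q .
\end{equation}

For a given $n$, call $z$ \emph{heavy} if $F_n(z)>\lambda/(2m_{t,s})$. Call a heavy point $z$ \emph{leading} if there is no heavy point $z'$ such that
\begin{equation}\label{f:lead}
D_n(z')\cap D_n(z)\ne\emptyset
\qquad\text{and}\qquad
|z'|<|z|-t-3K .
\end{equation}
The leading points $z$ for which $D_n(z)$ contains a given $x$ are gates for $(o,x)$, and their distances from $o$ differ by at most $t+3K$. So there are at most $C(t+1)$ of them. Define $G_n(z):=\e^{h(n-|z|)/q}F_n(z)$ if $z$ is leading, and $G_n(z):=0$ otherwise. Then \eqref{f:Holder} implies that
\begin{equation}\label{f:pack}
\sum_n\|G_n\|_q^q\le C(t+1)\|f\|_q^q .
\end{equation}

We need the following observation. \emph{Suppose that $z$ and $z'$ satisfy \eqref{f:lead}, and that either $d(c,z)<t+1$ or $z$ lies within $K$ of $[o,c]$. Then $z'$ lies within $K$ of $[o,c]$.}

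Indeed, take $x$ in $D_n(z')\cap D_n(z)$. If the conclusion fails, then the gate $z'$ lies within $K$ of $[c,x]$, and
\[
|c|+|x|-2|z'|-2K\le d(c,x)\le d(c,z)+|x|-|z|+2K .
\]
Thus $2|z'|\ge|c|+|z|-d(c,z)-4K$. This gives $|z'|\ge|z|-t-1-2K$ in the first case and $|z'|\ge|z|-3K$ in the second. Both contradict \eqref{f:lead}.

Now consider a ball $B_r(c)$ with $T_{j,t,s}f(c,r)>\lambda$, and the corresponding $n$. There are two cases.

\emph{Some heavy point lies within $K$ of $[o,c]$.} Choose such a point $z$ with $|z|$ minimal. By the observation, $z$ is leading. Since $d(z,c)\le|c|-|z|+2K$, the ball $B_r(c)$ is contained in the ball with centre $z$ and radius $n-|z|+t-s+j+2K+1$. Hence the union of all the balls of this kind has cardinality at most
\[
C\e^{h(t-s+j)}\sum_n\sum_{z\text{ leading}}\e^{h(n-|z|)}
\le C\e^{h(t-s+j)}\Big(\frac{m_{t,s}}\lambda\Big)^q\sum_n\|G_n\|_q^q .
\]

\emph{No heavy point lies within $K$ of $[o,c]$.} By the observation, every heavy $z$ with $k_{t,s}(c,z)=1$ is leading. The points that are not heavy contribute at most $\lambda/2$ to $T_{j,t,s}f(c,r)$. By \eqref{f:level},
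\[
\lambda\le C\e^{-ht}\,\e^{-h(r-t-j)/q}\,k_{t,s}G_n(c),
\]
whence
\[
\sharp B_r(c)\le C\e^{hj}\lambda^{-q}\big(\e^{-ht/q'}k_{t,s}G_n(c)\big)^q .
\]
The pair $(c,n)$ determines $r$. So the union of all the balls of this kind has cardinality at most
\[
C\e^{hj}\lambda^{-q}\big(\e^{-ht/q'}\|k_{t,s}\|_q\big)^q\sum_n\|G_n\|_q^q .
\]
In both cases \eqref{f:gain} and \eqref{f:pack} give the bound in \eqref{f:claim}.

\smallskip
\emph{Step IV: conclusion.} The space $\ell^{q,\infty}$ is normable, because $q>1$. By \eqref{f:decomp} and \eqref{f:claim},
\[
\|\cN f\|_{q,\infty}\le C\sum_{j\ge-K-2}\e^{-hj/q'}\sum_{t\ge0}(t+1)^{1+1/q}\e^{-\eta t}\,\|f\|_q\le C\|f\|_q ,
\]
which completes the proof.
\end{proof}

\begin{remark}\label{r:two}
The operator $\cN$ is never bounded on $L^2(X)$. A ball centred near the midpoint of $[o,x]$ shows that $\cN\One_{\{o\}}(x)\ge C^{-1}\e^{-h|x|/2}$, and this function is not in $\ell^2(Z)$.
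\end{remark}

\begin{remark}
If $\Gamma$ has rapid decay, or subexponential decay in the sense of \cite{MTY}, then the first inequality in \eqref{f:Hp} holds for all $p\ge2$. The proof of the second inequality used only indicator functions of balls. So for these groups $p_X$ is determined by testing $\cN$ on balls.
\end{remark}

\section{Flat half-planes}\label{s:flat}

In this section $M$ is the universal covering of a closed nonpositively curved manifold of rank one and dimension at least $2$. Call a geodesic segment \emph{flat} if it lies on a complete geodesic that bounds a flat half-plane. Let $H_T(u,v)$ be $1$ if there is a flat segment of length $T$ whose endpoints lie within $R+1$ of $u$ and of $v$, and $0$ otherwise. Define
\[
h_\flat:=\limsup_{T\to\infty}\frac1T\log\max\big(1,\|H_T\|_\infty\big).
\]
This number does not exceed the topological entropy of the geodesic flow on the set of vectors of higher rank, which is less than $h$ by a theorem of G.~Knieper \cite{K}.

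For a subset $Y$ of $M$, let $h_Y$ be the upper exponential growth rate, as $\ell\to\infty$, of the largest cardinality of a $1$-separated subset of $Y$ contained in the ball with radius $\ell$ and a fixed centre.

\begin{theorem}\label{t:flat}
The following hold:
\begin{enumerate}
\item if $p\ge2$, then $(H_p)$ holds if and only if $\sup_w\|H_T\|_{p,w}\le\e^{hT/p'+o(T)}$;
\item $p_M\le2h/(h-h_\flat)$, and $J_M=(2,\infty]$ if $h_\flat=0$;
\item if $M$ contains a convex subset isometric to $Y\times\BR$, then $h_Y<h$ and $p_M\ge2h^2/(h^2-h_Y^2)$. In particular, $p_M>2$ if $\Gamma$ contains $F_2\times\BZ$.
\end{enumerate}
\end{theorem}

\begin{proof}
We first prove (i). The condition is necessary because $H_T\le S_{T+2R+2}$. For the converse fix $T\ge2$ and $w$, and set $b:=d(w,\cdot)$. Parametrise $[c,x]$ by arc length, and cut it into $n$ pieces of length $T$ and a shorter remainder. Choose points $x_0=c,x_1,\dots,x_n$ of $Z$ within $R$ of the division points. Along $[c,x]$ the function $b$ is convex, with slope in $[-1,1]$.

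Suppose that $b$ increases by at least $T-1/T$ along a piece $[y,y']$. Then $d(w,y)+d(y,y')\le d(w,y')+1/T$, and comparison with a Euclidean triangle shows that $y$ lies within $2$ of $[w,y']$. So the corresponding pair $(x_i,x_{i+1})$ belongs to the support of $U_T$, defined with $D=2R+2$. Similarly, if $b$ decreases by at least $T-1/T$, then the pair belongs to the support of $U_T^*$.

We claim that there is an integer $N$, depending only on $T$ and $M$, with the following property. Suppose that a piece is of neither of these two kinds, that it has $N$ further pieces on each side, and that the slope of $b$ varies by at most $1/N$ on these $2N+1$ pieces. Then its endpoints lie within $1$ of those of a flat segment of length $T$.

If not, by cocompactness we may pass to a limit as $N\to\infty$. We obtain a complete geodesic $\sigma$ and a limit $b_\infty$ of normalised distance functions that is affine along $\sigma$, with slope of modulus at most $1-T^{-2}$. The distance from a point of $M$ does not have this property, so $b_\infty$ is the Busemann function of a point $\xi$ at infinity. By the first variation formula, the rays from $\sigma$ to $\xi$ meet $\sigma$ at a constant angle in $(0,\pi)$. Any two of them therefore bound a flat half-strip \cite[Proposition~II.9.3]{BH}. Thus $\sigma$ bounds a flat half-plane, a contradiction.

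The total variation of the slope is at most $2$. So all the pairs $(x_i,x_{i+1})$, except at most $B:=2N+2N(2N+1)$ of them, belong to the support of $W:=U_T+U_T^*+H_T$. The exceptional pairs and the pair $(x_n,x)$ belong to the support of $S_{T+2R}$. Summing over $n\le r/T$ and over the positions of the exceptional pairs, we get
\[
\|S_r\|_{p,w}\le C_T\,(r+1)^{B+1}\big(1+\|W\|_{p,w}\big)^{r/T},
\]
where $C_T$ does not depend on $r$ or $w$. By \eqref{f:U} and the assumption, $\|W\|_{p,w}\le\e^{hT/p'+o(T)}$ uniformly in $w$. Letting first $r$ and then $T$ tend to infinity gives $(H_p)$.

\smallskip
Next we prove (ii). The kernel $H_T$ is symmetric, so $\|H_T\|_{p,w}\le C\e^{hT/p}\|H_T\|_\infty$. Hence (i) applies as soon as $h_\flat+h/p\le h/p'$. The last assertion follows from Theorem~\ref{t:main} and Remark~\ref{r:two}.

\smallskip
Finally we prove (iii). Suppose that $(H_p)$ holds, and set $\theta:=h/p$. Fix $y_0$ in $Y$ and positive numbers $\ell$ and $v$. Consider $c=(y_0,0)$, $w=(y_0,-N)$ and the points $x=(y,-v)$, where $y$ ranges over a $1$-separated subset of the ball of $Y$ with centre $y_0$ and radius $\ell$. Then
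\begin{equation}\label{f:slice}
d(c,x)\le r:=\sqrt{\ell^2+v^2}
\qquad\text{and}\qquad
\lim_{N\to\infty}\big[d(w,x)-d(w,c)\big]=-v .
\end{equation}
Replace all these points by nearest points of $Z$, and let $\ell$ and $v$ tend to infinity with a fixed ratio. The second inequality in \eqref{f:Hp} gives $h_Y\ell+\theta v\le(h-\theta)r$ for every such ratio. Therefore $h_Y^2+\theta^2\le(h-\theta)^2$, that is, $2h\theta\le h^2-h_Y^2$. Since $(H_p)$ holds for some finite $p$, both inequalities in (iii) follow.

If $\Gamma$ contains $F_2\times\BZ$, then the union of the axes of a generator of $\BZ$ is a convex product $Y\times\BR$ invariant under $F_2$ \cite[Theorem~II.6.8]{BH}. It contains an orbit of $F_2$, so $h_Y>0$.
\end{proof}

\section{Three-manifolds}\label{s:three}

Suppose now that $M$ is the universal covering of a closed nonpositively curved three-manifold of rank one. The geometric decomposition of the quotient is realised by disjoint totally geodesic flat tori and Klein bottles \cite{Le,LS}. Their lifts, the \emph{walls}, form a locally finite family of planes that cuts $M$ into convex \emph{blocks}. There are finitely many blocks modulo $\Gamma$, and they are of two kinds.

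A \emph{Seifert block} is a product $Y\times\BR$. Here $Y$ is a Gromov hyperbolic surface with geodesic boundary and a cocompact nonelementary discrete group of isometries. Distinct boundary lines of $Y$ are not asymptotic. If two Seifert blocks share a wall, then their vertical directions in that wall are not parallel.

The stabiliser of an \emph{atoroidal block} is hyperbolic relative to the stabilisers of its walls. By \cite[Theorem~1.2.1]{HK} the block has isolated flats. Thus the circles at infinity of its walls are pairwise disjoint, and they are the only components of its Tits boundary with more than one point. If there are no walls, then $M$ is a single atoroidal block.

Let $h_S$ be the maximum of $h_Y$ over all Seifert blocks $Y\times\BR$, and set $h_S:=0$ if there are none.

\begin{theorem}\label{t:three}
The operator $\cN$ is bounded on $L^p(M)$ if and only if
\[
p>\frac{2h^2}{h^2-h_S^2}.
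\]
In particular, $J_M=(2,\infty]$ if and only if there are no Seifert blocks.
\end{theorem}

The proof requires two lemmata.

\begin{lemma}\label{l:walls}
There is a constant $D$ such that every geodesic $\sigma$ bounding a flat half-plane either lies within $D$ of a wall or is a union of at most three arcs, each contained in a Seifert block.
\end{lemma}

\begin{proof}
Let $\Pi$ be the half-plane. We may assume that $\sigma$ is not contained in a wall. If $\sigma$ meets a wall $W$, then it crosses it transversally. The set $\Pi\cap W$ is convex, has empty interior in $\Pi$ and separates $\Pi$. So it is a ray issuing from $\sigma$.

Suppose that $\sigma$ crosses $W$ into an atoroidal block $P$. The points at infinity of $\Pi\cap P$ form a connected set in the Tits metric, which meets $\partial_\infty W$ and is therefore contained in it. If $\sigma$ leaves $P$ through another wall $W'$, then $\partial_\infty W$ meets $\partial_\infty W'$, which is impossible. Otherwise $\sigma$ has an endpoint in $\partial_\infty W$. This is also impossible, because the distance from $W$ is convex along $\sigma$ and grows linearly after the crossing.

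Suppose next that $\sigma$ is contained in an atoroidal block $P$. Either $\Pi$ meets a wall of $P$ along a line parallel to $\sigma$, or $\Pi\subset P$ and its arc at infinity lies in the circle of a wall. In both cases $\sigma$ is parallel to a wall $W$, and is joined to it by a flat strip in $P$ perpendicular to $W$. If the widths of such strips were unbounded, cocompactness would produce a flat half-plane in an atoroidal block, perpendicular to a wall along its edge. Its arc at infinity would meet the circle of that wall without being contained in it. So the widths are bounded.

It remains to show that $\sigma$ cannot cross three consecutive walls $W_0$, $W_1$, $W_2$ separated by Seifert blocks. Set $L_i:=\Pi\cap W_i$. Let $Q$ be the part of $\Pi$ between $L_0$ and $L_1$, which lies in a block $Y\times\BR$, and let $\pi$ be the projection onto $Y$. The $\BR$-coordinate is affine on $Q$, so $d(\pi a,\pi a')^2$ is a quadratic form in $a-a'$.

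If this form were nondegenerate, $\pi(Q)$ would be a convex Euclidean region containing rays of two distinct boundary lines of $Y$. Since $Y$ is hyperbolic these rays would be parallel, which is excluded. Hence $\pi(Q)$ is a geodesic joining the two boundary lines. It meets each of them in a single point, so $L_1$ is vertical in $Y\times\BR$. For the same reason $L_1$ is vertical in the block on the other side of $W_1$, a contradiction.
\end{proof}

\begin{lemma}\label{l:block}
Suppose that $Y\times\BR$ is a Seifert block or a wall, that $b$ is a convex $1$-Lipschitz function on it, and that $b(y_0,0)=0$. Let $\Lambda$ be a $1$-separated subset of $Y$. Then for all $\theta\ge0$ and $\vep>0$
\[
\sum\e^{-\theta b(y,v)}\le C\exp\Big[\Big(\sqrt{h_S^2+\theta^2}+\vep\Big)t\Big]
\qquad\forall t\ge0,
\]
where the sum is over all $(y,v)$ in $\Lambda\times\BZ$ within $t$ of $(y_0,0)$. The constant $C$ depends only on $M$, $\theta$ and $\vep$.
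\end{lemma}

\begin{proof}
Fix $v$, set $\ell:=\sqrt{t^2-v^2}$, and let $B$ be the closed ball of $Y$ with centre $y_0$ and radius $\ell$. For each integer $j$ in $[0,\ell]$ define
\[
E_j:=\big\{y\in B:b(y,v)<-\sqrt{j^2+v^2}\,\big\}.
\]
This set is convex, and its distance from $y_0$ is at least $j$ because $b$ is $1$-Lipschitz. If it is not empty, let $y_*$ be the point of its closure nearest to $y_0$. By hyperbolicity, $d(y_0,y)\ge d(y_0,y_*)+d(y_*,y)-C$ for $y$ in $E_j$. So $E_j$ lies in a ball of radius $\ell-j+C$, and it contains at most $C\e^{(h_S+\vep/2)(\ell-j)}$ points of $\Lambda$.

On $B\setminus E_0$ we have $-b(\cdot,v)\le|v|$. If $j$ is the largest index with $y\in E_j$, then $-b(y,v)\le\sqrt{j^2+v^2}+1$. Hence the sum over $y$ is at most
\[
C\e^{\vep t/2}\sum_{0\le j\le\ell}\exp\Big[h_S(\ell-j)+\theta\sqrt{j^2+v^2}\Big].
\]
The exponent is a convex function of $j$ on $[0,\ell]$. Its values at the endpoints are $h_S\ell+\theta|v|$ and $\theta t$, and both are at most $\sqrt{h_S^2+\theta^2}\,t$. Summing over $j$ and $v$ gives the required estimate.
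\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:three}]
By Theorem~\ref{t:flat}~(iii), $h_S<h$. Set $p:=2h^2/(h^2-h_S^2)$ and $\theta:=h/p$, so that
\[
\sqrt{h_S^2+\theta^2}=h-\theta=h/p'.
\]
Let $Q_t(u,u')$ be $1$ if $d(u,u')\le t$ and both points lie within $D+R+1$ of the same Seifert block or wall, and $0$ otherwise. Each point is this close to a bounded number of blocks and walls. Apply Lemma~\ref{l:block} to the restriction of $d(w,\cdot)$, minus a constant. This bounds $Q_t\vp_w/\vp_w$. With $0$ in place of $\theta$ it bounds the row and column sums of $Q_t$. Hence $\|Q_t\|_{p,w}\le C\e^{(h/p'+\vep)t}$.

By Lemma~\ref{l:walls}, $H_T$ is dominated by the sum of the products $Q_{t_1}Q_{t_2}Q_{t_3}$ over nonnegative integers with $t_1+t_2+t_3\le T+C$. So $(H_p)$ holds by Theorem~\ref{t:flat}~(i), and $\cN$ is bounded on $L^q(M)$ for all $q>p$ by Theorem~\ref{t:main}.

It remains to show that $\cN$ is unbounded on $L^p(M)$, since interpolation then excludes smaller exponents. If $h_S=0$, this is Remark~\ref{r:two}. Otherwise take a Seifert block with $h_Y=h_S$. By cocompactness the growth function of $Y$ is submultiplicative up to a constant, so a ball of radius $\ell$ in $Y$ contains a $1$-separated set with at least $C^{-1}\e^{h_S\ell}$ points. Given an integer $r$, use the configuration in \eqref{f:slice} with
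\[
\ell:=\frac{h_S\,r}{h-\theta}
\qquad\text{and}\qquad
v:=\frac{\theta r}{h-\theta}.
\]
Then $h_S\ell=hr-\theta\Delta_r$, where $\Delta_r:=r+v$. Up to bounded additive errors in $r$ and $\Delta_r$, this provides a set $A$ as in Lemma~\ref{l:test} with $\sharp A\ge C^{-1}\e^{hr-\theta\Delta_r}$. Thus, for each large $r$ and every sufficiently large ball $E$ centred at $o$,
\[
\sharp\big\{\cN\One_E\ge C^{-1}\e^{-\theta\Delta_r}\big\}\ge C^{-1}\e^{h\Delta_r}\,\sharp E .
\]
The levels $\e^{-\theta\Delta_r}$ form a geometric progression, and $p\theta=h$. For any $k$, one ball $E$ serves for $k$ values of $r$ at once, and then $\|\cN\One_E\|_p^p\ge C^{-1}k\,\sharp E$. Since $k$ is arbitrary, $\cN$ is unbounded on $L^p(M)$.
\end{proof}

\begin{remark}
The threshold can be arbitrarily large on a fixed manifold. Let $\Sigma$ be a one-holed torus with a nonpositively curved metric that is a flat cylinder of circumference $1$ near the boundary. Glue two copies of $\Sigma\times(\BR/\BZ)$ to the ends of $(\BR/\BZ)^2\times[0,\ell]$, exchanging the two circle factors. The result is a graph manifold of rank one, and $h_S$ does not depend on $\ell$.

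Fix $s>h_S$. A geodesic between two orbit points in lifts of $\Sigma\times(\BR/\BZ)$ alternates between such lifts and full crossings of slabs $\BR^2\times[0,\ell]$. Hence
\[
\sum_{x\in Z}\e^{-s|x|}\le A\sum_{k\ge0}(AB_\ell)^k,
\qquad\text{where}\quad
B_\ell:=\sum_{v\in\BZ^2}\e^{-s\sqrt{\ell^2+|v|^2}}
\]
and $A$ does not depend on $\ell$. Since $B_\ell\to0$, we have $h\le s$ for large $\ell$. Thus $h\to h_S$ as $\ell\to\infty$. As $h$ depends continuously on $\ell$, the exponent $p_M$ takes every sufficiently large value.
\end{remark}

\begin{thebibliography}{CMPS}

\bibitem[ACT]{ACT} G.~Arzhantseva, C.~Cashen and J.~Tao, \emph{Growth tight actions}, Pacific J. Math. \textbf{278} (2015), 1--49.

\bibitem[B1]{B1} W.~Ballmann, \emph{Axial isometries of manifolds of non-positive curvature}, Math. Ann. \textbf{259} (1982), 131--144.

\bibitem[B2]{B2} W.~Ballmann, \emph{Nonpositively curved manifolds of higher rank}, Ann. of Math. \textbf{122} (1985), 597--609.

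\bibitem[BF]{BF} M.~Bestvina and K.~Fujiwara, \emph{A characterization of higher rank symmetric spaces via bounded cohomology}, Geom. Funct. Anal. \textbf{19} (2009), 11--40.

\bibitem[BH]{BH} M.R.~Bridson and A.~Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem[BS]{BS} K.~Burns and R.~Spatzier, \emph{Manifolds of nonpositive curvature and their buildings}, Publ. Math. IH\'ES \textbf{65} (1987), 35--59.

\bibitem[CMPS]{CMPS} N.~Chalmoukis, S.~Meda, E.~Papageorgiou and F.~Santagati, \emph{Uncentred maximal operators with respect to half balls on Damek--Ricci spaces}, arXiv:2604.27839.

\bibitem[CMS]{CMS} N.~Chalmoukis, S.~Meda and F.~Santagati, \emph{Spider's webs and sharp $L^p$ bounds for the Hardy--Littlewood maximal operator on Gromov hyperbolic spaces}, arXiv:2502.14640.

\bibitem[DS]{DS} C.~Dru\c tu and M.~Sapir, \emph{Relatively hyperbolic groups with rapid decay property}, Int. Math. Res. Not. (2005), 1181--1194.

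\bibitem[F]{F} K.~Fujiwara, \emph{Counterexamples to Hardy--Littlewood maximal inequalities on solvable groups}, arXiv:2610.08121.

\bibitem[FN]{FN} K.~Fujiwara and A.~Nevo, \emph{Hardy--Littlewood maximal operator on spaces with exponential volume growth}, arXiv:2505.07682.

\bibitem[H]{H} C.~Herz, \emph{Sur le ph\'enom\`ene de Kunze--Stein}, C. R. Acad. Sci. Paris S\'er. A \textbf{271} (1970), 491--493.

\bibitem[HK]{HK} G.C.~Hruska and B.~Kleiner, \emph{Hadamard spaces with isolated flats}, Geom. Topol. \textbf{9} (2005), 1501--1538.

\bibitem[I1]{I1} A.D.~Ionescu, \emph{A maximal operator and a covering lemma on non-compact symmetric spaces}, Math. Res. Lett. \textbf{7} (2000), 83--93.

\bibitem[I2]{I2} A.D.~Ionescu, \emph{An endpoint estimate for the Kunze--Stein phenomenon and related maximal operators}, Ann. of Math. \textbf{152} (2000), 259--275.

\bibitem[K]{K} G.~Knieper, \emph{The uniqueness of the measure of maximal entropy for geodesic flows on rank $1$ manifolds}, Ann. of Math. \textbf{148} (1998), 291--314.

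\bibitem[Le]{Le} B.~Leeb, \emph{$3$-manifolds with(out) metrics of nonpositive curvature}, Invent. Math. \textbf{122} (1995), 277--289.

\bibitem[LS]{LS} B.~Leeb and P.~Scott, \emph{A geometric characteristic splitting in all dimensions}, Comment. Math. Helv. \textbf{75} (2000), 201--215.

\bibitem[LMSV]{LMSV} M.~Levi, S.~Meda, F.~Santagati and M.~Vallarino, \emph{Hardy--Littlewood maximal operators on trees with bounded geometry}, Trans. Amer. Math. Soc. \textbf{378} (2025).

\bibitem[Li]{Li} H.-Q.~Li, \emph{La fonction maximale non centr\'ee sur les vari\'et\'es de type cuspidale}, J. Funct. Anal. \textbf{229} (2005), 155--183.

\bibitem[MTY]{MTY} Q.~Ma, S.~Tiwari and G.~Yu, \emph{Decay rate and the Baum--Connes conjecture for high rank cocompact lattices}, arXiv:2612.24252.

\bibitem[MPSV]{MPSV} S.~Meda, S.~Pigola, A.G.~Setti and G.~Veronelli, \emph{Hardy--Littlewood maximal operators on certain manifolds with bounded geometry}, arXiv:2502.13109.

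\bibitem[Si]{Si} A.~Sisto, \emph{Projections and relative hyperbolicity}, Enseign. Math. \textbf{59} (2013), 165--181.

\bibitem[Str]{Str} J.-O.~Str\"omberg, \emph{Weak type $L^1$ estimates for maximal functions on non-compact symmetric spaces}, Ann. of Math. \textbf{114} (1981), 115--126.

\bibitem[Y]{Y} W.~Yang, \emph{Statistically convex-cocompact actions of groups with contracting elements}, Int. Math. Res. Not. (2019), 7259--7323.

\end{thebibliography}

\end{document}
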